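\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[The exponent $9/7$ in the $GL(3)$ spectral aspect]{The exponent $9/7$ for $GL(3)\times GL(2)$ $L$-functions in the $GL(3)$ spectral aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a holomorphic or Maass Hecke cusp form $f$ for $SL(2,\Z)$, or take $f=E(z,1/2)$. We prove that every Hecke--Maass cusp form $\pi$ for $SL(3,\Z)$, with Langlands parameter $\mu$, satisfies
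\[
L(1/2,\pi\times f)\ll_{f,\epsilon}\|\mu\|^{9/7+\epsilon}=\|\mu\|^{3/2-3/14+\epsilon}.
\]
Neither generic position nor temperedness is assumed. The proof restricts a $GL(4)$ Eisenstein series to $GL(3)$, and replaces the Hecke amplifier by an average over a real unipotent group.
\end{abstract}
\maketitle

\section{Introduction}
Let $\pi$ be a Hecke--Maass cusp form for $SL(3,\Z)$ with coefficients $A_\pi(r,n)$ and Langlands parameter $\mu=(\mu_1,\mu_2,\mu_3)$. The $\mu_j$ have sum zero, and they are purely imaginary in the tempered case. Throughout, $f$ is a fixed holomorphic or Maass Hecke cusp form for $SL(2,\Z)$ with eigenvalues $\lambda_f(n)$, or the Eisenstein series $E(z,1/2)$, by which we mean $\lambda_f(n)=d(n)$. We study the central value of
\[
L(s,\pi\times f)=\sum_{r,n\geq 1}\frac{A_\pi(r,n)\lambda_f(n)}{(r^2n)^s}.
\]
Put $T=2+\max_j|\mu_j|$ and $M=2+\min_j|\mu_j|$. The analytic conductor is $\asymp T^4M^2$, so the convexity bound reads
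\begin{equation}\label{convex}
L(1/2,\pi\times f)\ll_{f,\epsilon}T^{1+\epsilon}M^{1/2}\leq T^{3/2+\epsilon}.
\end{equation}
One says that $\mu$ is in generic position if all $|\mu_j|$ and all $|\mu_i-\mu_j|$, $i\neq j$, are $\asymp T$. Under this hypothesis Sharma \cite[Theorem 1.1]{Sh} obtained the exponent $3/2-1/1960$. Our main result is the following.

\begin{theorem}\label{main}
Every Hecke--Maass cusp form $\pi$ for $SL(3,\Z)$ satisfies
\[
L(1/2,\pi\times f)\ll_{f,\epsilon}T^{9/7+\epsilon}.
\]
\end{theorem}

Our chief interest is in cuspidal $f$. The choice $f=E(z,1/2)$ gives $L(s,\pi)^2$, and hence a bound in degree three.

\begin{theorem}\label{standard}
Every Hecke--Maass cusp form $\pi$ for $SL(3,\Z)$ satisfies $L(1/2,\pi)\ll_\epsilon T^{9/14+\epsilon}$.
\end{theorem}

Both statements follow from \eqref{convex} and an estimate which keeps track of a drop in the conductor.

\begin{theorem}\label{refined}
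We have
\[
L(1/2,\pi\times f)\ll_{f,\epsilon}T^{\epsilon}\left(T^{6/7}M^{3/7}+T^{3/2}M^{-3/8}\right).
\]
\end{theorem}

For $M\geq T^{4/5}$ this is the conductor to the power $3/14+\epsilon$, and it is subconvex as soon as $M\geq T^{4/7+\eta}$ with $\eta>0$ fixed. For $M\leq T^{4/7}$, and in particular for self-dual $\pi$, we obtain nothing beyond \eqref{convex}. We also do not reach the Weyl-type bound $T^{1+\epsilon}$.

The first subconvex bounds in degree three concerned a fixed $GL(3)$ form and are due to X.~Li \cite{XLi} and Munshi \cite{Mu}. For varying $\pi$ in generic position, Blomer and Buttcane \cite{BB} proved $L(1/2,\pi)\ll T^{3/4-1/120000}$ with the $GL(3)$ Kuznetsov formula, which is also the tool of \cite{Sh}. Kumar, Mallesham and Singh \cite{KMS} treated $L(1/2,\pi\times f)$ in a region near the walls. Assuming only $M\asymp T$, Nelson \cite{Ne2} obtained $L(1/2,\pi)\ll T^{3/4-1/372+\epsilon}$, and Yang \cite[Theorem B]{Ya} obtained $L(1/2,\pi\times f)\ll T^{3/2-1/52+\epsilon}$ for cuspidal $f$. Both are cases of theorems in arbitrary rank. The latter is the best previous bound known to us for our problem; for tempered $\pi$ and in the $t$-aspect, \cite[Theorem A]{Ya} saves $1/20$. Han \cite{Ha} recently obtained the exponent $9/7$ in the opposite aspect, with $\pi$ fixed and $f$ varying, by the delta method. That bound is not uniform in $\pi$.

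We bound the period which represents $L(1/2,(f\boxplus f)\times\pi)=L(1/2,\pi\times f)^2$ on $GL(4)\times GL(3)$. The passage to such an isobaric sum is taken from \cite{Ne2,Ya}. The use of microlocalised vectors, and of their approximate invariance under a tube around a centraliser, comes from Nelson--Venkatesh \cite{NV} and Nelson \cite{Ne1}, following Bernstein--Reznikov \cite{BR}. We evaluate the archimedean integral by a formula of Li, Liu, Su and Sun \cite{LLSS}.

The new feature is the choice of the tube. Since $f\boxplus f$ is fixed, the relevant centraliser is unipotent modulo the centre, and the test vector can be made almost invariant under a piece of it whose length is a power of $T$. This acts as an amplifier and costs much less than Hecke operators. In rank one, translates of vectors in fixed representations were used to a similar end by Blomer, Jana and Nelson \cite{BJN}. The problem becomes a lattice point count, which we solve up to a factor $T^\epsilon$.

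\section{Sketch}
Suppose that $M\asymp T$. Choose $Y\leq T$ and write $\delta=Y^{-1/2}$, $K=(T/Y)^3$. Let $G=GL_4(\R)$ and $H=GL_3(\R)$. We construct unit vectors $\Phi$ and $\varphi$, attached to $f\boxplus f$ and to $\pi$, whose period over $GL_3(\Z)\backslash H$ has size
\[
|\cP|\approx|L(1/2,\pi\times f)|^2(\delta^9K^{-3})^{1/2}.
\]
Because the $L$-function is a square, one dyadic range of the determinant captures it, and no approximate functional equation is needed.

In a suitably skewed basis of $\R^4$, let $J$ be the $\delta$-neighbourhood of a bounded piece of the centraliser of a regular nilpotent matrix. Translating $\Phi$ by an element of $J$ hardly changes $|\cP|$. We average over $J$ and apply Cauchy--Schwarz to remove $\Phi$. What remains is a count of integral points in the image of $J$ in $H\backslash G$, a region of volume $(K\delta)^3$. If the count is $O(1+(K\delta)^3)$, then $|\cP|^2\ll 1+(K\delta)^{-3}$, that is,
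\[
|L(1/2,\pi\times f)|^4\ll T^9Y^{-9/2}+Y^6.
\]
The two terms agree for $Y=T^{6/7}$, which gives the exponent $9/7$.

We need the count only on average against $|\varphi|^2$. The points are pairs of integer vectors with $v_1w_1+\dots+v_4w_4=1$. An average over the centre of $H$ and the divisor bound remove this equation. One more average, over a one-parameter group which almost preserves $|\varphi|$, thickens the region until the geometry of numbers applies.

\section{Preliminaries}
Implied constants may depend on $f$ and $\epsilon$. The letter $c$ denotes non-zero constants depending at most on $f$ and on the choice of Haar measures. We embed $H$ in $G$ by $h\mapsto\diag(h,1)$. All statements of this section also apply to the twists $\pi\otimes|\det|^{iu}$, $u\in\R$.

We order the parameters so that
\begin{equation}\label{unitary}
\Re\mu=(\vartheta,-\vartheta,0),\qquad 0\leq\vartheta\leq 2/5,\qquad \Im\mu_1=\Im\mu_2\ \text{ if }\vartheta\neq0.
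\end{equation}
This is possible by unitarity and \cite{LRS}.

If $f$ is cuspidal, let $m=2$ and let $\sigma$ be the representation generated by $f$. Otherwise let $m=1$ and let $\sigma$ be the trivial representation of $GL(1)$. Put $k=4/m$ and $L(s)=L(s,\pi\times\sigma)$, so that
\[
L(s,\pi\times f)^2=L(s)^k.
\]
Let $\nu_f=(k_f-1)/2$ if $f$ is holomorphic of weight $k_f$. Let $\nu_f\in i\R$ be the spectral parameter if $f$ is a Maass cusp form, and let $\nu_f=0$ if $m=1$. Write $\kappa=\Re\nu_f$. Finally $\varepsilon_f=1$ for odd Maass forms, and $\varepsilon_f=0$ otherwise.

\subsection{Archimedean integrals}
Let $N_n$ and $\bar B_n$ be the upper unipotent and the lower triangular subgroups of $GL_n(\R)$, and let $u_{ij}(x)$ be the elementary matrices. For $\nu\in\mathbb C^n$, let $I(\nu)$ be the space of smooth functions on $GL_n(\R)$ with
\[
F(bg)=\chi_\nu(b)F(g)\quad(b\in\bar B_n),\qquad \chi_\nu(b)=\prod_j|b_{jj}|^{\nu_j+j-(n+1)/2}.
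\]
For $n=4$ we include the factor $\operatorname{sgn}(\det b)^{\varepsilon_f}$ in $\chi_\nu$. Then $\pi_\infty\cong I(\mu)$. The Jacquet integral $W_F(g)=\int_{N_n}F(ug)\bar\psi(\sum_j u_{j,j+1})\,du$ is entire in $\nu$. Here $\psi(x)=\exp(2\pi ix)$ on $G$, and we use the conjugate character on $H$. For $n=2$ we have
\begin{equation}\label{kirillov}
W_F(\diag(y,1))=|y|^{1/2+\nu_1}\int_\R F(u_{12}(x))\bar\psi(xy)\,dx.
\end{equation}
For $F\in I(\nu)$ on $G$ and $F'\in I(\mu)$ on $H$, define
\begin{align*}
Z(s,F,F')&=\int_{N_3\backslash H}W_F(h)W_{F'}(h)|\det h|^{s-1/2}dh,\\
\Lambda(s,F,F')&=\int_HF(zh)F'(h)|\det h|^{s-1/2}dh,\qquad
z=\left(\begin{smallmatrix}0&0&1&1\\0&1&0&1\\1&0&0&1\\0&0&0&1\end{smallmatrix}\right).
\end{align*}
Let $\gamma(s)=i^{\varepsilon_f}\Gamma_\R(1-s+\varepsilon_f)/\Gamma_\R(s+\varepsilon_f)$, where $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$.

\begin{lemma}[Li--Liu--Su--Sun]\label{llss}
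There is a fixed linear form $\theta$ with real coefficients such that
\begin{equation}\label{orbit}
\Lambda(s,F,F')=c\,e^{\theta(s,\nu,\mu)}\,Z(s,F,F')\prod_{i+j\leq4}\gamma(s+\nu_i+\mu_j)
\end{equation}
whenever the real parts of $s-1/2$, $\nu$ and $\mu$ are small. If $F,F'$ vary in entire families, and the integrand of $\Lambda$ is supported in a fixed compact set, then \eqref{orbit} holds as an identity of meromorphic functions of $(s,\nu,\mu)$.
\end{lemma}
\begin{proof}
The point $(\bar B_4z,\bar B_3)$ has trivial stabiliser in $H$ (see \S\ref{basis}), so it lies in the unique open $H$-orbit on the product of the flag varieties. The main theorem of \cite{LLSS} is \eqref{orbit}, with $\theta=0$, for a particular pair of matrices representing this orbit. Changing the pair by fixed elements of $\bar B_4$, $\bar B_3$ and $H$ produces a factor $ce^{\theta}$. The last assertion follows from the joint meromorphic continuation of $Z$, see \cite{Ja}.
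\end{proof}

For $w$ bounded, $t$ real and large, and real $|u|\leq|t|^{1/2}$, Stirling's formula gives
\begin{equation}\label{stirling}
|\gamma(\tfrac12+w+it)|\asymp|t|^{-\Re w},\qquad
\frac{\gamma(\frac12+w+it+iu)}{\gamma(\frac12+w+it)}=\Big|\frac{t}{2\pi}\Big|^{-iu}\Big(1+O\Big(\frac{1+u^2}{|t|}\Big)\Big).
\end{equation}

\subsection{Eisenstein series}
Let $\bt\in\R^k$ have distinct entries with sum zero. Put $\nu(\bt)=i\bt$ if $m=1$, and
\[
\nu(\bt)=(\nu_f+it_1,-\nu_f+it_1,\nu_f+it_2,-\nu_f+it_2)\quad\text{if }m=2.
\]
Let $\Pi_\bt$ be unitarily induced from $\sigma|\cdot|^{it_1}\otimes\dots\otimes\sigma|\cdot|^{it_k}$. The Jacquet integral of the Levi factor maps $I(\nu(\bt))$ to the archimedean component of $\Pi_\bt$. Let $\|F\|$ be the norm of the image of $F$, where for $m=2$ we give $\sigma_\infty$ the Kirillov norm.

Let $\mathcal E(g,F)$ be the Eisenstein series attached to this image and to the spherical vectors at the finite places. We normalise it so that its Whittaker function on $G$ is $W_F$. By the Casselman--Shalika formula \cite{Sha}, this multiplies the usual series by a product of values of $L(\cdot,\sigma\times\tilde\sigma)$. The $L^2$ theory of Eisenstein series \cite{MW} therefore gives
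\begin{equation}\label{plancherel}
\Big\|\int w(\bt)\mathcal E(\cdot,F_\bt)\,d\bt\Big\|^2=c\int|w(\bt)|^2\|F_\bt\|^2\prod_{i<j}|L(1+it_i-it_j,\sigma\times\tilde\sigma)|^2d\bt
\end{equation}
for a smooth family $F_\bt$ and a smooth $w$ with compact support in $t_1>\dots>t_k$. The norm on the left is that of $L^2(\R^\times GL_4(\Z)\backslash G)$.

For $F'\in I(\mu)$, let $\varphi_{F'}$ be the smooth level one form in $\pi$ whose Whittaker function on $H$ is $W_{F'}$.

\begin{lemma}\label{unfold}
Let $\eta\in C_c^\infty(0,\infty)$ have Mellin transform $\tilde\eta$, and let $y>0$. For large $A$,
\begin{multline*}
\int_{GL_3(\Z)\backslash H}\mathcal E(x,F)\varphi_{F'}(x)\,\eta\Big(\frac{|\det x|}{y}\Big)dx\\
=c\int_{(A)}\tilde\eta(\tfrac12-s)y^{1/2-s}Z(s,F,F')\prod_{j=1}^kL(s+it_j)\,ds.
\end{multline*}
\end{lemma}
\begin{proof}
This is the Rankin--Selberg unfolding \cite{JS}; see \cite{IY} for non-cuspidal forms. The integral converges because $\varphi_{F'}$ decays rapidly. The constant term of $\mathcal E$ along the $(3,1)$ parabolic vanishes if $m=2$, and restricts to a sum of minimal Eisenstein series on $H$ if $m=1$. In both cases it contributes nothing. The other Fourier coefficients along that radical form one $GL_3(\mathbb Q)$-orbit. Unfolding this orbit, and then the Whittaker expansion of $\varphi_{F'}$, gives the adelic integral of the two Whittaker functions against $\eta$. Mellin inversion and the unramified computation finish the proof.
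\end{proof}

\subsection{Lattice points weighted by a cusp form}
Let $\varphi=\varphi_{F'}$, $W=W_{F'}$ and
\[
\|W\|^2=\int_{N_2\backslash GL_2(\R)}|W(\diag(g,1))|^2dg.
\]
Let $X_y$ be the part of $GL_3(\Z)\backslash H$ with $|\det x|=y$, with its invariant probability measure. For a lattice $\cL$ and a convex body $\cC$ in $\R^3$, let $n(\cL,\cC)$ be the largest number of points of $\cL$ in a translate of $\cC$.

\begin{lemma}\label{mass}
Let $A\in GL_3(\R)$. Let $\cL(x)$ be either $\Z^3xA$ or $\Z^3\,{}^tx^{-1}A$, and let $V$ be its covolume for $x\in X_y$. Then, uniformly in $F'$, $y$, $A$ and $\cC$,
\[
\int_{X_y}|\varphi(x)|^2\,n(\cL(x),\cC)^2dx\ll T^\epsilon\|W\|^2\Big(1+\frac{\vol\cC}{V}\Big)^2.
\]
\end{lemma}
\begin{proof}
We may take $y=1$. The Petersson norm of $\varphi$ is $c\,\|W\|(\operatorname{Res}_{s=1}L(s,\pi\times\tilde\pi))^{1/2}$, see \cite{JS}. So $\|W\|$ does not change if $\varphi$ is replaced by a right translate or by $\varphi({}^tx^{-1})$. By John's theorem it therefore suffices to treat $\cL(x)=\Z^3x$ and a ball $\cC$.

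We have $S(R):=\sum_{r^2n\leq R}|A_\pi(r,n)|^2\ll T^\epsilon R$ for all $R>0$. This follows from the bounds of \cite{Li} for $L(s,\pi\times\tilde\pi)$ near $s=1$, by Rankin's trick if $R\leq T^{100}$ and by a contour shift otherwise. The $GL(3)\times GL(3)$ unfolding now gives
\begin{multline*}
\int_{X_1}|\varphi(x)|^2\,\#\{v\in\Z^3\text{ primitive}:|vx|^3\leq R\}\,dx\\
=c\int_{O(3)}\int_{N_2\backslash GL_2(\R)}|W(\diag(g,1)o)|^2\,\frac{S(R|\det g|)}{|\det g|}\,dg\,do\ll T^\epsilon R\|W\|^2.
\end{multline*}
The same holds for the dual lattice. Let $\operatorname{ht}(x)\gg1$ be the reciprocal of the shortest length of a non-zero vector of $\Z^3x$ or of its dual. Then the set $\operatorname{ht}\geq R$ has $|\varphi|^2$-mass $\ll T^\epsilon R^{-3}\|W\|^2$, and so $\int|\varphi|^2\operatorname{ht}^2\ll T^\epsilon\|W\|^2$. If $\lambda_1\leq\lambda_2\leq\lambda_3$ are the successive minima of $\Z^3x$, a ball of radius $R$ contains
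\[
\ll\prod_j(1+R/\lambda_j)\ll1+R/\lambda_1+R^2\lambda_3+R^3\ll(1+R^3)\operatorname{ht}(x)
\]
lattice points. The lemma follows.
\end{proof}

\section{The set up}
By \eqref{convex} we may assume that $M\geq T^{4/7}$, that $T$ is large, and that $|L(1/2)|\geq1$.

\subsection{Passing to a maximum}
Let $u_0\in\R$ maximise $|L(1/2+iu)|(1+|u|)^{-10}$. By convexity $u_0\ll T^{1/5}$. We replace $\pi$ by $\pi\otimes|\det|^{iu_0}$ and $\mu_j$ by $\mu_j+iu_0$, and we keep the values of $T$ and $M$. This does not decrease $\cM:=|L(1/2)|$, and now
\begin{equation}\label{max}
|L(\tfrac12+iu)|\leq\cM(1+|u|)^{10},\qquad L'(\tfrac12+iu)\ll\cM(1+|u|)^{11}\log T.
\end{equation}
The first bound holds by the choice of $u_0$. Up to a constant it extends to $1/2\leq\Re s\leq3$ by Phragm\'en--Lindel\"of. With exponent $11$ it extends to $\Re s\geq1/2-1/\log T$ by the functional equation. Cauchy's formula then gives the second bound.

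Write $T_j=\Im\mu_j$. The smallest $|T_j|$ is $\asymp M$ and the other two are $\asymp T$. Put
\begin{equation}\label{params}
C=|T_1T_2T_3|,\quad Y=\min(|T_1|,|T_2|,|T_3|,C^{2/7}),\quad\delta=Y^{-1/2},\quad K=C/Y^3.
\end{equation}
Then $Y\gg T^{4/7}$ and $K\delta\geq1$.

\subsection{A skewed basis}\label{basis}
Let $q_j=-Y/T_j\in[-1,1]$, $\ell_0=1$ and $\ell_j=(q_1\cdots q_j)^{-1}$, so that $|\ell_3|=K$. Let $\be_1,\be_2,\be_3,\be$ be the standard row vectors of $\R^4$ and let $\be^*={}^t\be$. Thus $H$ is the common stabiliser of $\be$ and $\be^*$. Let $g_0$ be the matrix with rows
\[
\be,\quad\ell_1(\be_1+\be),\quad\ell_2(\be_2+\be),\quad\ell_3(\be_3+\be).
\]
For a $4\times4$ matrix $X$ put $X^\flat=g_0Xg_0^{-1}$, with rows and columns numbered from $0$ to $3$. Let $\|X\|=\max|X^\flat_{ij}|$. \emph{All $O$-terms for $4\times 4$ matrices refer to this norm.} In the new coordinates
\[
\be g_0^{-1}=(1,0,0,0),\qquad g_0\be^*=\ell_3\,{}^t(q_1q_2q_3,q_2q_3,q_3,1).
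\]
For $h\in H$ the top row of $h^\flat$ is $(1,0,0,0)$, and
\begin{equation}\label{hflat}
h^\flat_{ji}=h_{ji}\ell_j/\ell_i,\qquad h^\flat_{j0}=\ell_j(1-h_{j1}-h_{j2}-h_{j3})\qquad(1\leq i,j\leq3).
\end{equation}
Define $\tau$ and $D$ by
\[
\tau^\flat=\begin{pmatrix}0&1&q_1&q_1q_2\\0&0&1&q_2\\0&0&0&1\\0&0&0&0\end{pmatrix},\qquad
D^\flat=\begin{pmatrix}0&0&0&0\\1&-q_1&0&0\\0&1&-q_2&0\\0&0&1&-q_3\end{pmatrix}.
\]
Direct multiplication shows that
\begin{equation}\label{relations}
\be D=0,\quad D\be^*=0,\quad\tau D=1-\ell_3^{-1}\be^*\be\tau^3,\quad D\tau=1-\ell_3^{-1}\tau^3\be^*\be.
\end{equation}
Hence $h_\alpha=\exp(\alpha D)$ lies in $H$. Moreover $\tr((\tau D-D\tau)X)=0$ whenever $\be X=0$ and $X\be^*=0$, and therefore
\begin{equation}\label{invariance}
\tr(\tau h_\alpha^{-1}hh_\alpha)=\tr(\tau h)\qquad(h\in H).
\end{equation}

Let $B^+=z^{-1}\bar B_4z$, $N^-=z^{-1}N_4z$ and $B^-=\bar B_3\subset H$. Under $g\mapsto g^\flat$ the first two become the upper triangular group and the lower unipotent group. The third becomes the group of invertible lower triangular matrices with
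\begin{equation}\label{diagonal}
g^\flat_{00}=1,\qquad g^\flat_{jj}=1-q_j\sum_{i<j}g^\flat_{ji}\tau^\flat_{ij}\qquad(1\leq j\leq3).
\end{equation}
So $h_\alpha\in B^-$, $B^+\cap B^-=\{1\}$, and the Lie algebras of $B^+$ and $B^-$ are complementary. By the inverse function theorem, every $g$ with $\|g-1\|$ small factors in each of $B^+B^-$, $B^-B^+$ and $B^+N^-$, with factors $1+O(\|g-1\|)$. This is uniform in $(q_1,q_2,q_3)\in[-1,1]^3$.

\subsection{The period}
Fix a small $c_1>0$, and then $c_2>0$ which is small in terms of $c_1$. Constants in $O$-terms which display $c_1$ do not depend on $c_1$ or $c_2$. Let $\phi(g)=\phi_0((g^\flat-1)/(c_1\delta))$, where $\phi_0$ is a fixed smooth function with values in $[0,1]$. We choose it so that $\phi(g)=1$ for $\|g-1\|\leq c_1\delta$ and $\phi(g)=0$ for $\|g-1\|\geq2c_1\delta$. Define $F_\bt\in I(\nu(\bt))$ and $F'\in I(\mu)$ by
\begin{align*}
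F_\bt(bzn)&=\chi_{\nu(\bt)}(b)\,\phi(n)\,e^{-iY\tr(\tau n)}&&(b\in\bar B_4,\ n\in N^-),\\
F'(\beta^-\beta^+)&=\chi_\mu(\beta^-)\,\phi(\beta^+)&&(\beta^-\in B^-,\ \beta^+\in B^+\cap H),
\end{align*}
and by zero outside these open sets.

Let $w(\bt)\ll(\log T)^9$ be a smooth probability density, supported where $t_j-t_{j+1}\asymp(\log T)^{-3}$ for all $j<k$. Put
\[
\Phi=\int w(\bt)\mathcal E(\cdot,F_\bt)\,d\bt,\qquad\varphi=\varphi_{F'},\qquad W=W_{F'}.
\]
Fix a non-zero smooth $\eta\geq0$, supported in $[1/2,2]$, with $\tilde\eta\geq0$ on $i\R$. Let $y_0$ be the constant multiple of $|T_1/T_3|$ supplied by Lemma \ref{local} below. Our period is
\[
\cP(g,\alpha)=\int_{GL_3(\Z)\backslash H}\Phi(xg)\varphi(xh_\alpha)\,\eta\Big(\frac{|\det x|}{y_0}\Big)dx.
\]
We consider it for $|\alpha|\leq c_2$ and for $g$ in
\[
J=\{g_1p:\ g_1\in G,\ \|g_1-1\|\leq c_2\delta,\ p\in\R[\tau],\ \|p-1\|\leq c_2\}.
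\]
Since $\R[\tau]$ has dimension $4$, and Haar measure is invariant under conjugation, we have $\vol J\asymp\delta^{12}$.

\begin{theorem}\label{lower}
For all $g\in J$ and $|\alpha|\leq c_2$, the period is non-zero and
\[
|\cP(g,\alpha)|\gg T^{-\epsilon}\cM^k(\delta^9K^{-3})^{1/2}\|\Phi\|\|W\|.
\]
\end{theorem}

\begin{theorem}\label{upper}
We have
\[
\frac{1}{\vol J}\int_J\int_{|\alpha|\leq c_2}|\cP(g,\alpha)|\,d\alpha\,dg\ll T^\epsilon\|\Phi\|\|W\|.
\]
\end{theorem}

\begin{proof}[\textbf{Proof of Theorems \ref{main}, \ref{standard} and \ref{refined}}]
Comparing the two estimates gives $\cM^k\ll T^\epsilon C^{3/2}Y^{-9/4}$. Thus, for the original $\pi$,
\[
|L(1/2,\pi\times f)|\leq\cM^{k/2}\ll T^\epsilon C^{3/4}Y^{-9/8}\ll T^\epsilon(C^{3/7}+C^{3/4}M^{-9/8}).
\]
As $C\asymp T^2M$, this is Theorem \ref{refined}. For $T^{4/7}\leq M\leq T$ both terms are $\ll T^{9/7}$. For $M<T^{4/7}$ the bound \eqref{convex} implies both Theorem \ref{refined} and Theorem \ref{main}. Theorem \ref{standard} is the case $m=1$.
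\end{proof}

\section{Analytic properties of the test vectors}
We first record that, for any fixed $A>0$,
\begin{equation}\label{volume}
\vol\{h\in H:\|h-1\|\leq A\delta\}\asymp_A\delta^9K^{-3}.
\end{equation}
Indeed, since $(h-1)\be^*=0$, the last column of $(h-1)^\flat$ is a bounded combination of the others. By \eqref{hflat}, the map $(h_{j1},h_{j2},h_{j3})\mapsto(h^\flat_{j0},h^\flat_{j1},h^\flat_{j2})$ has determinant $\pm\ell_j^3/(\ell_1\ell_2)$. The product of these determinants over $j=1,2,3$ is $\pm K^3$.

Put $\Theta=|T_1T_3|^\kappa|T_1|^\vartheta$, and write $gF$ for the right translate of $F$.

\begin{lemma}\label{local}
There is a constant $c_0>0$ such that the following holds with $y_0=c_0|T_1/T_3|$. For $g\in J$ and $|\alpha|\leq c_2$ there is a number $Z_0=Z_0(g,\alpha)$ with $|Z_0|\asymp\Theta\delta^9K^{-3}$ and
\[
y_0^{-iu}Z(\tfrac12+iu,gF_\bt,h_\alpha F')=Z_0\Big(\frac{C}{8\pi^3}\Big)^{2iu}(1+O(c_1))
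\]
for all real $|u|\leq T^{1/10}$ and all $\bt\in\operatorname{supp}w$. Moreover $Z(s,gF_\bt,h_\alpha F')$ is holomorphic and $\ll(T+|s|)^{O(1)}$ in each strip $1/2\leq\Re s\leq A$.
\end{lemma}
\begin{proof}
Write $g=g_1p$ as in the definition of $J$. The matrix $zpz^{-1}$ is lower triangular with equal positive diagonal entries, so $\chi_{\nu(\bt)}$ is trivial on it. Hence
\begin{equation}\label{integrand}
F_\bt(zhg)F'(hh_\alpha)=\chi_\mu(h_\alpha)\,F_\bt(zp^{-1}hg_1p)\,F'(h_\alpha^{-1}hh_\alpha),\qquad|\chi_\mu(h_\alpha)|\asymp1.
\end{equation}
Suppose that this is non-zero. Then $h\in B^+(1+O(c_1\delta))$, and $h=\beta(1+O(c_1\delta))$ for some $\beta\in B^-$. So $\beta\in B^+(1+O(c_1\delta))$. Factoring the last bracket in $B^+B^-$ and using $B^+\cap B^-=\{1\}$, we get $\beta=1+O(c_1\delta)$. Thus $h=1+O(c_1\delta)$.

For such $h$ write
\[
p^{-1}hg_1p=\beta_1^+n\in B^+N^-,\qquad h_\alpha^{-1}hh_\alpha=\beta^-\beta_2^+\in B^-B^+,
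\]
with all four factors $1+O(c_1\delta)$. The function $\tr(\tau\,\cdot)$ vanishes on $B^+$, and $p$ commutes with $\tau$. Together with \eqref{invariance} this gives
\[
\tr(\tau n)=\tr(\tau h)+\tr(\tau g_1)+O(c_1^2\delta^2),\qquad\tr(\tau\beta^-)=\tr(\tau h)+O(c_1^2\delta^2).
\]
From \eqref{diagonal}, $T_jq_j=-Y$ and $Y\delta^2=1$ we obtain $\chi_\mu(\beta^-)=e^{iY\tr(\tau\beta^-)}(1+O(c_1))$. Also $\chi_{\nu(\bt)}(z\beta_1^+z^{-1})=1+O(\delta)$. The phases depending on $h$ cancel, and \eqref{integrand} equals
\[
\chi_\mu(h_\alpha)\,e^{-iY\tr(\tau g_1)}\,\phi(n)\phi(\beta_2^+)\,(1+O(c_1)).
\]
The weight $\phi(n)\phi(\beta_2^+)$ lies in $[0,1]$, does not depend on $\bt$, and equals $1$ for $\|h-1\|\leq c_2\delta$. Since $\delta|u|=o(1)$, \eqref{volume} gives
\[
\Lambda(\tfrac12+iu,gF_\bt,h_\alpha F')=\Lambda_0(g,\alpha)(1+O(c_1)),\qquad|\Lambda_0(g,\alpha)|\asymp\delta^9K^{-3}.
\]

With $g_0$ and $Y$ held fixed, the formulas for $F_\bt$ and $F'$ define entire families in $\nu$ and $\mu$. So Lemma \ref{llss} applies. The parameter $\mu_j$ occurs in $4-j$ of its gamma factors. By \eqref{stirling}, the reciprocal of their product equals its value at $u=0$, $\bt=0$, multiplied by
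\[
\big((2\pi)^{-6}|T_1^3T_2^2T_3|\big)^{iu}(1+o(1)).
\]
By \eqref{unitary}, that value has size $|T_1|^{\kappa+3\vartheta}|T_2|^{-2\vartheta}|T_3|^\kappa=\Theta$. Since $|T_1^3T_2^2T_3|=C^2|T_1/T_3|$, the first assertion follows, with $c_0$ chosen to absorb the dependence of $e^\theta$ on $s$.

For the second assertion, $\Lambda$ is entire and bounded in vertical strips. The factors $\gamma(s+\nu_i+\mu_j)^{-1}$ have no poles in $\Re s>2/5$, unless $f$ is holomorphic and $i=2$. In that case $2\kappa$ is odd, and we pair $i=2$ with $i=1$ by
\[
\gamma(s+\kappa)\gamma(s-\kappa)=\pm(2\pi)^{2s-1}\Gamma(1-s+\kappa)/\Gamma(s+\kappa).
\]
Stirling's formula completes the proof.
\end{proof}

\begin{lemma}\label{norms}
We have $\|\Phi\|^2\|W\|^2\ll T^\epsilon\Theta^2\delta^9K^{-3}$.
\end{lemma}
\begin{proof}
Let $U$ be the unipotent radical of the upper $(2,2)$ parabolic, and put $R(x,x',u)=F_\bt(u_{12}(x)u_{34}(x')uz)$ for $u\in U$. By \eqref{kirillov} and the translation invariance of the norm,
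\[
\|F_\bt\|^2=c\int_U\iint|yy'|^{2\kappa}|\widehat R(y,y',u)|^2dy\,dy'\,du,
\]
where the Fourier transform is taken in $x,x'$. This is also true for $m=1$, when $\kappa=0$. For $u\in N_4$ we have $(z^{-1}uz)^\flat_{ji}=u_{4-j,4-i}\ell_j/\ell_i$. So the support of $R$ has measure
\[
\ll\delta^6\prod_{j>i}|\ell_i/\ell_j|=\delta^6K^{-3}|q_2|.
\]
The variables $x,x'$ enter through $x/q_3$ and $x'/q_1$, and hence $\partial_x^i\partial_{x'}^jR\ll_{i,j}|T_3|^i|T_1|^j$. Use $|y|^{2\kappa}\leq|T_3|^{2\kappa}(1+|y/T_3|^{2\lceil\kappa\rceil})$, the same for $y'$ with $T_1$, and Plancherel's theorem. We get
\begin{equation}\label{normF}
\|F_\bt\|^2\ll|T_1T_3|^{2\kappa}\delta^6K^{-3}|q_2|.
\end{equation}
By \eqref{plancherel}, $\|\Phi\|^2$ satisfies the same bound up to a power of $\log T$.

Next let $u(v)=u_{13}(v_1)u_{23}(v_2)$. For $\xi\in\R^2$ define $F'_\xi\in I(\mu_1,\mu_2)$ by
\[
F'_\xi(g)=|\det g|^{1/2}\int_{\R^2}F'(\diag(g,1)u(v))\bar\psi(\xi\cdot v)\,dv.
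\]
Computing the Jacquet integral in stages gives $W(\diag(g,1))=|\det g|^{1/2}W_{F'_\xi}(g)$, where $\xi$ is the bottom row of $g$. By \eqref{unitary} the representation $I(\mu_1,\mu_2)$ is irreducible and unitary, so its Kirillov norm is $GL_2(\R)$-invariant. Therefore
\[
\|W\|^2=c\int_{\R^2}\int_{\R^\times}|W_{F'_\xi}(\diag(y,1))|^2\frac{dy}{|y|}d\xi=c\int_{\R^2}\int_\R|y|^{2\vartheta}|\widehat{R'}(y,v)|^2dy\,dv,
\]
where $R'(x,v)=F'(u_{12}(x)u(v))$ and the Fourier transform is taken in $x$.

By \eqref{hflat}, $B^+\cap H$ consists of the upper triangular elements of $H$ with all row sums $1$. Thus $u_{12}(x)u(v)=\diag(r_1,r_2,1)\beta^+$, where $r_2=1+v_2$ and $r_1=1+xr_2+v_1$. The non-constant entries of $(\beta^+)^\flat$ are
\[
\frac1{r_1},\quad\frac1{r_2},\quad\frac{q_2x}{r_1},\quad q_3\Big(1-\frac1{r_2}\Big),\quad q_2q_3\Big(1-\frac{1+x}{r_1}\Big).
\]
So $R'$ is supported where $r_1-1$, $r_2-1$ and $q_2x$ are $\ll\delta$, a set of measure $\ll\delta^3/|q_2|$. There $R'\ll1$ and $\partial_xR'\ll|T_1|$. As before this gives $\|W\|^2\ll|T_1|^{2\vartheta}\delta^3/|q_2|$. Multiplying by \eqref{normF} proves the lemma.
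\end{proof}

\section{Proof of Theorem \ref{lower}}
We apply Lemma \ref{unfold} and move the contour to $\Re s=1/2$, as Lemma \ref{local} permits. The range $|u|>T^{1/10}$ is negligible by the decay of $\tilde\eta$. By \eqref{max}, for $\bt\in\operatorname{supp}w$,
\[
\prod_{j=1}^kL(\tfrac12+iu+it_j)=L(\tfrac12+iu)^k+O\big(\cM^k(1+|u|)^{44}(\log T)^{-2}\big).
\]
For $|u|\leq T^{1/10}$, the functional equation and \eqref{stirling} give
\[
L(\tfrac12+iu)=\zeta\Big(\frac{C}{8\pi^3}\Big)^{-imu}\,\overline{L(\tfrac12+iu)}\,(1+o(1)),
\]
where $|\zeta|=1$ and $\zeta$ does not depend on $u$. As $k$ is even and $mk=4$, it follows that
\[
L(\tfrac12+iu)^k\Big(\frac{C}{8\pi^3}\Big)^{2iu}=\zeta^{k/2}|L(\tfrac12+iu)|^k(1+o(1)).
\]
Lemma \ref{local} now yields
\[
\frac{\cP(g,\alpha)}{c\,\zeta^{k/2}Z_0}=\int_{|u|\leq T^{1/10}}\tilde\eta(-iu)|L(\tfrac12+iu)|^k(1+O(c_1))\,du+O\Big(\frac{\cM^k}{(\log T)^2}\Big).
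\]
We choose $c_1$ so that the $O(c_1)$ term has modulus at most $1/2$. We have $\tilde\eta(-iu)\geq0$ and $\tilde\eta(0)>0$. By \eqref{max}, $|L(1/2+iu)|\geq\cM/2$ on an interval of length $\gg1/\log T$ around $0$. Hence the real part of the integral is $\gg\cM^k/\log T$, and
\[
|\cP(g,\alpha)|\gg\cM^k\,\Theta\,\delta^9K^{-3}/\log T.
\]
The theorem follows from Lemma \ref{norms}.\qed

\section{Reduction to a counting problem}
Let $\Gamma$ be the principal congruence subgroup of level $2$ in $GL_4(\Z)$, and let $\Gamma_H=\Gamma\cap H$. Passing to $\Gamma$ costs a constant, and it will ensure that two integers below are non-zero. Let $\mathcal X$ be the part of $\Gamma_H\backslash H$ with $y_0/2\leq|\det x|\leq2y_0$.

\subsection{Cauchy--Schwarz}
Taking absolute values and folding, we find
\[
\frac1{\vol J}\int_J|\cP(g,\alpha)|\,dg\ll\int_{\Gamma\backslash G}|\Phi(g)|P_\alpha(g)\,dg,
\]
where
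\[
P_\alpha(g)=\frac1{\vol J}\int_{\mathcal X}|\varphi(xh_\alpha)|\sum_{\gamma\in\Gamma}1_J(x^{-1}\gamma g)\,dx.
\]
Since $P_\alpha$ is supported on $|\det g|\asymp y_0$, the right side is $\ll\|\Phi\|\|P_\alpha\|_{L^2(\Gamma\backslash G)}$. Now
\[
\|P_\alpha\|^2=\frac{1}{(\vol J)^2}\int_{\mathcal X}\int_{\mathcal X}|\varphi(xh_\alpha)\varphi(x'h_\alpha)|\sum_{\gamma\in\Gamma}\vol(\gamma xJ\cap x'J)\,dx'dx.
\]
The kernel is symmetric in $x$ and $x'$, so
\[
\|P_\alpha\|^2\leq\frac1{\vol J}\int_{\mathcal X}|\varphi(xh_\alpha)|^2\sum_{\gamma\in\Gamma_H\backslash\Gamma}\vol\{x'\in H:x'^{-1}\gamma x\in JJ^{-1}\}\,dx.
\]
Two elements of the last set differ by some $h\in H\cap(JJ^{-1})^2$. Such an $h$ equals $p+O(\delta)$ with $p\in\R[\tau]$. In the skewed coordinates the vectors $\be\tau^j$, $0\leq j\leq3$, form a bounded unitriangular matrix. So $\be h=\be$ forces $p=1+O(\delta)$. By \eqref{volume} we conclude that
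\begin{equation}\label{schur}
\|P_\alpha\|^2\ll(K\delta)^{-3}\int_{\mathcal X}|\varphi(xh_\alpha)|^2N(x)\,dx,
\end{equation}
where $N(x)=\#\{\gamma\in\Gamma_H\backslash\Gamma:\gamma x\in HJJ^{-1}\}$.

We integrate \eqref{schur} over $\alpha$, move $h_\alpha$ into the argument of $N$, and separate the centre of $H$, under which $|\varphi|$ is invariant. Write $z_\lambda=\diag(\lambda,\lambda,\lambda,1)$. It remains to bound, on average against $|\varphi(x)|^2$ with $|\det x|=y_0$, the quantity
\[
\mathcal N(x)=\int_{1/2}^2\int_{|\alpha|\leq c_2}N(xz_\lambda h_\alpha)\,d\alpha\,d\lambda.
\]

\subsection{Coordinates}
A coset $\Gamma_H\gamma$ is determined by the integer vectors $v=\be\gamma=(v',d)$ and $w=\gamma^{-1}\be^*={}^t(w',d')$. They satisfy
\begin{equation}\label{quadric}
dd'=1-v'\cdot w',\qquad d,d'\text{ odd}.
\end{equation}
For $x\in H$ define polynomials $a=\sum a_j\xi^j$ and $b=\sum b_j\xi^j$ of degree at most $3$ by
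\[
vx=\be\,a(\tau),\qquad x^{-1}w=b(\tau)\be^*.
\]
Up to their order, the vectors $\ell_3^{-1}\tau^j\be^*$ also form a bounded unitriangular matrix in the skewed coordinates. So if $\gamma$ is counted by $N(x)$, then coefficientwise
\begin{equation}\label{condition}
a=1+O(c_2),\qquad b\equiv a^{-1}+O(\delta)\pmod{\xi^4}.
\end{equation}

Now fix $x$ with $|\det x|=y_0$. The vector $\ba=(a_1,a_2,a_3)$ depends linearly and bijectively on $v'$, and $\bb=(b_1,b_2,b_3)$ likewise on $w'$. They run over lattices $\cL_1(x)$ and $\cL_2(x)$ of the two types in Lemma \ref{mass}. The covolumes are $y_0/|\ell_1\ell_2\ell_3|$ and $|\ell_1\ell_2|/(y_0|\ell_3|^3)$. Since $y_0\asymp|T_1/T_3|=|\ell_1\ell_2/\ell_3|$, \emph{both covolumes are $\asymp K^{-2}$.}

Let $s_1,s_2,s_3$ be the elementary symmetric functions of $q_1,q_2,q_3$, and let $s_0=1$. Then $\be\tau^{3-j}\be^*=\ell_3s_j$. Put
\[
l(\ba)=a_3+s_1a_2+s_2a_1,\qquad\sD\ba=(a_2,\ a_3,\ -s_3a_1-s_2a_2-s_1a_3).
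\]
We have $d=vx\be^*=a_0+\ell_3l(\ba)$. Since $l(\sD\ba)=-s_3a_1$, we also have
\begin{equation}\label{linv}
Kl(e^{\alpha\sD}\ba)=Kl(\ba)+O(|\ba|)\qquad(|\alpha|\leq1).
\end{equation}
By \eqref{relations}, replacing $x$ by $xz_\lambda h_\alpha$ replaces $\ba$ by $\lambda e^{\alpha\sD}\ba$ and $\bb$ by $\lambda^{-1}e^{-\alpha\sD}\bb$. It therefore replaces $a_0$ by $\lambda r$, where
\begin{equation}\label{defr}
r=d/\lambda-\ell_3\,l(e^{\alpha\sD}\ba).
\end{equation}
The coefficients of $\xi,\xi^2,\xi^3$ in $(r+a_1\xi+a_2\xi^2+a_3\xi^3)^{-1}$ form the vector
\[
\iota(r,\ba)=\Big(-\frac{a_1}{r^2},\ -\frac{a_2}{r^2}+\frac{a_1^2}{r^3},\ -\frac{a_3}{r^2}+\frac{2a_1a_2}{r^3}-\frac{a_1^3}{r^4}\Big).
\]
Condition \eqref{condition} at the point $xz_\lambda h_\alpha$ thus implies $|\ba|\leq1$, $r\in[1/3,3]$ and
\[
\Psi(r,\alpha):=\iota(r,e^{\alpha\sD}\ba)-e^{-\alpha\sD}\bb\ll\delta.
\]

It also implies $d,d'\ll K$. By \eqref{quadric} and the divisor bound, $(\ba,\bb)$ determines $(d,d')$ in $O(T^\epsilon)$ ways. Since $d\neq0$, \eqref{linv} and \eqref{defr} give $|\partial r/\partial\lambda|\asymp|d|\gg1+K|l(\ba)|$. Changing the variable $\lambda$ to $r$, we get $\mathcal N(x)\ll T^\epsilon\mathcal S(x)$, where
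\[
\mathcal S(x)=\sum_{\substack{\ba\in\cL_1(x)\\|\ba|\leq1}}\ \sum_{\bb\in\cL_2(x)}\frac{\vol\{(r,\alpha)\in[\frac13,3]\times[-1,1]:\Psi(r,\alpha)\ll\delta\}}{1+K|l(\ba)|}.
\]

\begin{theorem}\label{count}
We have
\[
\int_{X_{y_0}}|\varphi(x)|^2\mathcal S(x)\,dx\ll T^\epsilon(K\delta)^3\|W\|^2.
\]
\end{theorem}

\begin{proof}[\textbf{Proof of Theorem \ref{upper}}]
By \eqref{schur} and Theorem \ref{count} we have $\int_{|\alpha|\leq c_2}\|P_\alpha\|^2d\alpha\ll T^\epsilon\|W\|^2$. Now apply Cauchy--Schwarz in $\alpha$.
\end{proof}

\section{Proof of Theorem \ref{count}}
\subsection{Rescaling}
We split the sum dyadically according to the size of $\max_j|a_j|^{1/j}$. There is one range in which this is at most $\rho=\delta^{1/3}$, and there are $O(\log T)$ ranges in which it lies in $(\rho/2,\rho]$ with $\delta^{1/3}<\rho\leq2$. Fix one range and put
\[
K_1=\rho^3K,\qquad\delta_1=\delta/\rho^3\leq1,\qquad\omega=\delta_1^{1/2}.
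\]
Then $K_1\omega^2=K\delta\geq1$. Two of the $|q_j|$ are $\asymp Y/T\ll K^{-1/3}\leq\rho$, and hence
\begin{equation}\label{symm}
s_1\ll1,\qquad s_2\ll\rho(\rho+|s_1|),\qquad s_3\ll\rho^3.
\end{equation}

We divide $a_j$, $b_j$ and $\Psi_j$ by $\rho^j$, and keep the same names. The lattices now have covolume $\asymp K_1^{-2}$, and the formula for $\iota$ is unchanged. The operator $\sD$ becomes
\[
\sD\ba=(\rho a_2,\ \rho a_3,\ -s_3\rho^{-2}a_1-s_2\rho^{-1}a_2-s_1a_3),
\]
which is bounded by \eqref{symm}. The condition on $\Psi$ becomes
\begin{equation}\label{tolerance}
\Psi_1\ll\rho^2\delta_1,\qquad\Psi_2\ll\rho\delta_1,\qquad\Psi_3\ll\delta_1.
\end{equation}
The denominator in $\mathcal S$ is at least $1+K_1|l_*(\ba)|$, where
\[
l_*(\ba)=\frac{a_3+s_1\rho^{-1}a_2+s_2\rho^{-2}a_1}{\max(1,|s_1|/\rho)}.
\]
By \eqref{symm}, $l_*$ lies in a fixed compact set of linear forms, none of which is a multiple of $a_1$. By \eqref{linv}, $l_*(e^{\alpha\sD}\ba)=l_*(\ba)+O(1/K_1)$ for bounded $\ba$.

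For convex bodies $\cC_1,\cC_2$ which do not depend on $x$, Lemma \ref{mass} and Cauchy--Schwarz give
\begin{equation}\label{product}
\int_{X_{y_0}}|\varphi|^2\,n(\cL_1,\cC_1)\,n(\cL_2,\cC_2)\,dx\ll T^\epsilon\|W\|^2(1+K_1^2\vol\cC_1)(1+K_1^2\vol\cC_2).
\end{equation}
Below we omit the common factor $T^\epsilon\|W\|^2$.

Suppose first that $\omega\gg1$, so that $K_1\asymp K\delta$. Both $\ba$ and $\bb$ are bounded. The vectors $\ba$ with $1+K_1|l_*(\ba)|\asymp R$ lie in a slab of volume $\ll R/K_1$. By \eqref{product}, each dyadic $R$ contributes $\ll R^{-1}(1+K_1R)K_1^2\ll(K\delta)^3$. So we may assume that $\omega$ is small, and then $|\ba|\asymp1$.

\subsection{The contribution of a small cube}
Cover the range of $(\ba,r,\alpha)$ by a grid of cubes of side $\omega$ in $\R^5$. Fix a cube with centre $(\ba^0,r^0,\alpha^0)$. Define
\[
\Delta(r,\ba)=a_1^4+4r^2(a_2^2-a_1a_3),\qquad\Delta^0=\Delta(r^0,e^{\alpha^0\sD}\ba^0).
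\]

\begin{lemma}\label{measure}
For fixed $\ba$ and $\bb$, the pairs $(r,\alpha)$ for which $(\ba,r,\alpha)$ lies in the cube and \eqref{tolerance} holds have measure $\ll\delta_1^2/(|\Delta^0|+\omega)$.
\end{lemma}
\begin{proof}
Write $\ba'=e^{\alpha\sD}\ba$ and $\bb'=e^{-\alpha\sD}\bb$. The vector $\partial_r\Psi=\partial_r\iota(r,\ba')$ vanishes only for $\ba'=0$, so one of its components has modulus $\gg1$ throughout the cube. This gives the bound $\omega\delta_1=\delta_1^2/\omega$. We may therefore assume that $|\Delta^0|$ exceeds a large multiple of $\omega$.

If the set is non-empty, then $\bb'=\iota(r,\ba')+O(\omega)$ on the whole $(r,\alpha)$-square. We have
\[
\partial_\alpha\Psi_1=\rho\Big(b_2'-\frac{a_2'}{r^2}\Big),\qquad\partial_\alpha\Psi_2=\rho\Big(b_3'-\frac{a_3'}{r^2}+\frac{2a_1'a_2'}{r^3}\Big).
\]
So the Jacobian matrix of $(\Psi_1,\Psi_2)$ with respect to $(r,\rho\alpha)$ is $Q+O(\omega)$, where $Q$ is the value at the centre of
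\[
\begin{pmatrix}2a_1'r^{-3}&-2a_2'r^{-2}+a_1'^2r^{-3}\\[2pt]
2a_2'r^{-3}-3a_1'^2r^{-4}&\ -2a_3'r^{-2}+4a_1'a_2'r^{-3}-a_1'^3r^{-4}\end{pmatrix}.
\]
This matrix has determinant $r^{-7}\Delta(r,\ba')$, so $Q^{-1}\ll1/|\Delta^0|$. Hence $Q^{-1}\,{}^t(\Psi_1,\Psi_2)$ has derivative within $1/2$ of the identity on a convex set. It is thus injective, with Jacobian $\asymp1$. By the first two conditions in \eqref{tolerance}, the measure is $\ll\rho^3\delta_1^2/(\rho|\Delta^0|)\ll\delta_1^2/|\Delta^0|$.
\end{proof}

Next we count the lattice points. By \eqref{tolerance},
\[
\bb=e^{\alpha\sD}\iota(r,e^{\alpha\sD}\ba)+O(\delta_1).
\]
Expand the right side to first order at the centre; the error is $O(\omega^2)=O(\delta_1)$. So for each $\ba$ the vector $\bb$ lies in a translate of a box $\cC_2$ with sides $\ll\omega,\omega,\delta_1$, and this box depends only on the cube. Here $1+K_1^2\vol\cC_2\ll(K\delta)^2$.

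If $|l_*(\ba^0)|$ exceeds a large multiple of $\omega$, we take for $\cC_1$ the $\ba$-cube. Its factor in \eqref{product}, divided by the denominator, is $\ll K_1\omega^3/|l_*(\ba^0)|$. Otherwise we split according to $1+K_1|l_*(\ba)|\asymp R$. Each part lies in a slab $\cC_1$ of volume $\ll\omega^2R/K_1$, and gives $R^{-1}(1+K_1\omega^2R)\ll K_1\omega^2$. In both cases, up to a logarithm, \eqref{product} and Lemma \ref{measure} bound the contribution of the cube by
\[
\frac{K_1\omega^3}{|l_*(\ba^0)|+\omega}\cdot(K\delta)^2\cdot\frac{\delta_1^2}{|\Delta^0|+\omega}=\frac{(K\delta)^3\,\omega^5}{(|l_*(\ba^0)|+\omega)(|\Delta^0|+\omega)}.
\]

\subsection{Summing over the cubes}
The last denominator varies by a bounded factor on each cube, so we may replace the sum by an integral. Substitute $\ba\mapsto e^{-\alpha\sD}\ba$, which changes $l_*$ by $O(1/K_1)=O(\omega)$. It remains to show that
\begin{equation}\label{last}
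\int_{r\asymp1}\int_{|\ba|\asymp1}\frac{d\ba\,dr}{(|l_*(\ba)|+\omega)(|\Delta(r,\ba)|+\omega)}\ll(\log T)^2.
\end{equation}
We claim that $d\Delta$ and $dl_*$ are linearly independent at every zero of $\Delta$ in this region. If $a_1\neq0$, then $\partial_r\Delta=-2a_1^4/r\neq0$ there, whereas $l_*$ does not involve $r$. If $a_1=0$, then $a_2=0$, $a_3\neq0$ and $d\Delta=-4r^2a_3\,da_1$, whereas $l_*$ is not a multiple of $a_1$. This proves the claim.

So near each zero of $\Delta$ the functions $l_*$ and $\Delta$ are part of a coordinate system, and by compactness this is uniform in the point and in $l_*$. These neighbourhoods contribute $O(\log^2(1/\omega))$ to \eqref{last}. On their complement $|\Delta|\gg1$, and the contribution is $O(\log(1/\omega))$. This proves \eqref{last}, and Theorem \ref{count} follows on summing over $\rho$.\qed

\end{document}
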